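\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\apriv}{\alpha_{\mathrm{priv}}}
\newcommand{\astat}{\alpha_{\mathrm{stat}}}

\begin{document}

\title{\bf Sublinear adaptive data reuse is equivalent to differential privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $k$ statistical problems are solved on the same data, each chosen after seeing the earlier solutions. Sample splitting keeps the answers valid at a cost linear in $k$, and differential privacy is known to reduce this cost to about $\sqrt k$. We prove a converse, for every task whose error is a supremum of expectations of bounded functions. Up to constant factors in the sample size and a small slack in accuracy, the minimax error of the whole interaction equals the value of a single estimation problem, in which the loss is penalised by $k$ times an average squared Hellinger distance. It follows that there are three regimes. With $n\ll\sqrt k$ observations the data are useless, with $\sqrt k\ll n\ll k$ the attainable accuracy is exactly that of differentially private estimation, and with $n\gg k$ it is that of unrestricted estimation. In particular, $k$ adaptive quantile queries with unrestricted range require $\Theta(k)$ observations, a hypothesis class can be learned $k$ times from $o(k)$ observations if and only if its Littlestone dimension is finite, and $k$ selections among $M$ candidates require $\Theta(\sqrt k\log M)$ observations.
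\end{abstract}

\section{Introduction} \label{sec:intro}

Data sets are routinely analysed many times, with each analysis chosen in the light of those before it. Guarantees derived for a procedure fixed in advance then no longer apply. The classical remedy is to reserve a fresh part of the sample for each of the $k$ analyses. \citet{dwork15} and \citet{bassily16} showed that one can do much better. Their `transfer theorem' states that differentially private answers which are accurate on the sample are also accurate on the population, and it leads to sample sizes growing roughly like $\sqrt k$. This paper establishes a converse, and so determines which statistical problems allow any asymptotic saving over sample splitting.

The question matters because some elementary problems have no private solution. For instance, on an unrestricted ordered domain no private algorithm can find an approximate median or learn a threshold \citep{bun15,alon19}. But an analyst who only wants valid answers has no need to protect individuals, so these results do not, by themselves, say anything about data reuse. Indeed, \citet{cummings16} show that a threshold can be learned in such a way that no post-processing of the output overfits. The methods of \citet{feldman17} and \citet{blanc23} answer adaptive median queries from about $\sqrt k$ observations, but they need a finite range. To our knowledge it was unknown whether the range restriction can be dropped and, more generally, whether there are tasks which permit reuse but not privacy.

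A satisfactory converse should: 1) apply to arbitrary mechanisms, assuming only that their answers are accurate on the population; 2) cover general estimation and learning tasks; 3) reduce the interaction to a problem with a single query, so that it can be checked on examples; and 4) preserve the sample size up to constants. Theorem \ref{th:main} below has these four properties. It compares the minimax error $R(n,k)$, for $k$ adaptive queries and $n$ observations, with a penalised minimax risk $\Phi(m,k)$, for one query and $m$ observations, and states that
\[
\Phi(m,k)-14\,n/m\;\le\; R(n,k)\;\le\;\Phi(m,k)+64\,m/n
\]
for all $m$, $n$ and $k$. From this we deduce that $o(k)$ observations achieve exactly those accuracies that are achievable under differential privacy, apart from the boundary value, and that $O(\sqrt k)$ observations are then enough.

The closest earlier results are the lower bounds of \citet{hardt14} and \citet{steinke15}. They hold for arbitrary mechanisms and show that order $\sqrt k$ observations are needed, but they concern the estimation of means. The dependence on the accuracy and on the size of the data universe, again for means, is studied by \citet{lyu25} and \citet{gribelyuk26}, while \citet{cohen26} ask whether the mechanism must be randomised. \citet{ligett19} give a condition which is necessary and sufficient for a given mechanism to generalise on linear queries. It presupposes accuracy on the sample and constrains the whole interaction, so it does not identify the sample size that a task requires. \citet{nissim18} prove lower bounds for mechanisms whose output cannot be post-processed into an overfitting query, which is an additional requirement. \citet{bun23} show that privacy, replicability and perfect generalisation are equivalent for statistical problems. These are sufficient conditions for validity, whereas we start from validity and derive them.

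Section \ref{sec:background} defines the tasks and the interaction. Section \ref{sec:reduction} gives the reduction to a penalised problem, and Section \ref{sec:smoothing} shows how smoothing an estimator lowers its penalty. The three regimes are derived in Section \ref{sec:regimes}, and Section \ref{sec:examples} treats quantiles, classification and selection. The longer proofs are in the Supplementary Material (SM) that follows the references.

\section{Background on adaptive data analysis} \label{sec:background}

A \emph{task} consists of a finite set $\cX$ of observations, a finite set $\cY$ of answers and a loss
\begin{equation} \label{eq:loss}
L(P,y)=\max_{f\in\cF_y}Pf .
\end{equation}
Here $P$ is a distribution on $\cX$, $Pf$ is the expectation of $f$ under $P$, and each $\cF_y$ is a closed set of functions $\cX\to[-1,1]$ containing the zero function. Thus $0\le L\le1$. The absolute error of a bounded mean has this form. So does the excess risk in any learning problem with a loss $\ell\in[0,1]$, for which $\cF_y$ consists of the differences $\ell(y,\cdot)-\ell(y',\cdot)$.

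No constant in our general results depends on the task. We therefore handle infinite problems as \emph{families} of tasks, obtained for example by restricting to all finite subsets of the domain. For a family, each minimax quantity defined below means its supremum over the members. A single task is a family with one member.

The interaction is that of \citet{dwork15}. A \emph{mechanism} receives an i.i.d.\ sample $z_1,\dots,z_n$ from an unknown distribution $\mu$ on a finite set $\cZ$. In round $t=1,\dots,k$ an \emph{analyst} submits a query $\phi_t:\cZ\to\cX$, and the mechanism returns $y_t\in\cY$. The query asks for the task to be solved for $\phi_t(\mu)$, the distribution of $\phi_t(z)$ when $z\sim\mu$. For example, $\phi_t$ could compute the residuals of a model built from earlier answers. Both parties may be randomised, have memory and use unlimited computation. The mechanism sees the whole function $\phi_t$. The analyst may depend on $\mu$ and on the mechanism, but learns about the sample only from the answers. The minimax error is
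\[
R(n,k)=\sup_{\cZ}\;\inf_{\text{mechanism}}\;\sup_{\mu,\,\text{analyst}}\;\frac1k\sum_{t=1}^k\E\,L\{\phi_t(\mu),y_t\},
\]
and the sample complexity is $n(k,\alpha)=\min\{n\ge1:R(n,k)\le\alpha\}$. Replacing the average over rounds by a maximum inside the expectation gives $R_{\max}(n,k)\ge R(n,k)$. Our lower bounds thus apply to $R_{\max}$ too, and Section \ref{sec:regimes} gives corresponding upper bounds.

An \emph{estimator} $A$ based on $m$ observations maps each $x\in\cX^m$ to a distribution $A(x)$ on $\cY$, from which the answer is drawn. Its risk is
\[
\err(A,P)=\E\,L(P,y),\qquad x\sim P^m,\quad y\sim A(x).
\]
It is $(\varepsilon,\delta)$-\emph{differentially private} if $A(x)(E)\le e^\varepsilon A(x')(E)+\delta$ for all $E\subseteq\cY$ and all $x,x'$ differing in one coordinate \citep[see][]{dwork06}.

\section{Reducing $k$ queries to one penalised problem} \label{sec:reduction}

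Let $H^2(p,q)=\sum_y\{p(y)^{1/2}-q(y)^{1/2}\}^2$ be the squared Hellinger distance. For $x\sim P^m$, let $x^{(i)}$ be $x$ with its $i$-th coordinate replaced by an independent draw from $P$. We measure the roughness of an estimator, as a function of the data, by
\[
\pen(A,P)=\frac1m\sum_{i=1}^m\E\,H^2\{A(x),A(x^{(i)})\},
\]
and for real $k\ge0$ we define the penalised minimax risk
\begin{equation} \label{eq:Phi}
\Phi(m,k)=\inf_A\,\sup_P\,\big\{\err(A,P)+k\,\pen(A,P)\big\},
\end{equation}
where $A$ is based on $m$ observations. This involves no interaction, and the number of queries appears only as the weight of the penalty. It is non-decreasing in $k$ and, since observations can be ignored, non-increasing in $m$.

\begin{Theorem} \label{th:main}
For every family of tasks and all integers $m,n,k\ge1$,
\[
\Phi(m,k)-14\,\frac nm\;\le\;R(n,k)\;\le\;\Phi(m,k)+64\,\frac mn .
\]
\end{Theorem}

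If $m(k,\alpha)$ is the least $m$ with $\Phi(m,k)\le\alpha$, the theorem gives, for every $\gamma>0$,
\begin{equation} \label{eq:sizes}
m(k,\alpha+\gamma)\le\lceil14\,n(k,\alpha)/\gamma\rceil,\qquad
n(k,\alpha+\gamma)\le\lceil64\,m(k,\alpha)/\gamma\rceil .
\end{equation}
So the two sample sizes agree up to factors that depend only on the slack $\gamma$.

The upper bound is proved in SM \ref{sm:upper}. The mechanism answers each query by applying an optimal estimator to a new bootstrap sample of size $m$. Its analysis adapts the average leave-one-out approach of \citet{feldman18} to the Hellinger distance. Resampling as a source of stability is also central to \citet{blanc23}.

The lower bound, proved in SM \ref{sm:lower}, is the main contribution. It uses a population of $m$ individuals, at most $n$ of whom are in the sample. In each round the analyst does the following:
\begin{enumerate}
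\item regards the mechanism, conditionally on the history, as an estimator whose input is the list of values assigned to the $m$ individuals;
\item finds a distribution that maximises the penalised risk of this estimator, and draws the values from it;
\item adds to each individual's score a centred measure of how strongly that individual's value influenced the answer;
\item retires any individual whose score has reached one.
\end{enumerate}
The expected total score bounds the accumulated penalty. Only sampled individuals have scores that drift upwards, and each contributes a bounded amount before being retired. Hence the penalty must be small in an average round.

Encrypting the queries and retiring suspected individuals are ideas of \citet{hardt14} and \citet{steinke15}, whose scores derive from the fingerprinting codes of \citet{tardos08}. Those scores and query distributions are designed for means. Here both are computed from the mechanism itself, which is why the argument applies to every task.

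\section{Smoothing the estimator} \label{sec:smoothing}

To see how $\Phi$ depends on $k$, we need to convert additional observations into a smaller penalty. Running $A$ on one of $r$ independent blocks, chosen at random, in general divides the penalty only by $r$. This corresponds to sample splitting. We obtain a factor of order $r^2$ by averaging the \emph{square roots} of the output probabilities.

Given blocks $x^1,\dots,x^r\in\cX^m$, regard $A(x^b)^{1/2}$ as a unit vector in $\mathbb R^{\cY}$ and put
\begin{equation} \label{eq:smooth}
\psi=\frac1r\sum_{b=1}^rA(x^b)^{1/2},\qquad v=(\psi,\,1-\|\psi\|),\qquad u=v/\|v\| .
\end{equation}
The smoothed estimator $\tilde A$ draws a coordinate of $u$ with probability equal to its square. It returns the corresponding element of $\cY$, or a fixed answer $y_0$ if the extra coordinate is drawn.

\begin{Theorem} \label{th:smooth}
For every $P$,
\[
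\err(\tilde A,P)\le\err(A,P)+\frac m2\,\pen(A,P),\qquad
\pen(\tilde A,P)\le\frac4{r^2}\,\pen(A,P).
\]
Consequently $\Phi(rm,r^2k/8)\le\Phi(m,k)$ whenever $m\le k$.
\end{Theorem}

The proof is in SM \ref{sm:smooth}. When $m\le k$, the bias introduced by smoothing is already paid for by the penalty. Combining Theorems \ref{th:main} and \ref{th:smooth}, with $r=\lceil(8k'/k)^{1/2}\rceil\le4(k'/k)^{1/2}$, gives
\[
R(n',k')\le R(n,k)+14\,\frac nm+256\,\frac m{n'}\Big(\frac{k'}k\Big)^{1/2},\qquad m\le k\le k'.
\]
Suppose then that some mechanism answers $k\ge\lceil14n/\gamma\rceil$ queries from $n$ observations, where $0<\gamma<1$. Every larger number $k'$ of queries can be answered from $O\{\gamma^{-2}n(k'/k)^{1/2}\}$ observations, with an additional error of at most $2\gamma$.

\section{Identifying the three regimes} \label{sec:regimes}

Three accuracies are associated with a family of tasks. The first, $\alpha_0$, is the minimax risk of estimators that ignore the data. The second, $\astat=\lim_m\Phi(m,0)$, is the limiting minimax risk of unrestricted estimators. For the third, fix $\varepsilon\in(0,1]$ and a positive sequence $\delta_m$ such that
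\begin{equation} \label{eq:delta}
m\,\delta_m\to0,\qquad m^{-1}\log\delta_m\to0 .
\end{equation}
Let $D(m)$ be the minimax risk of $(\varepsilon,\delta_m)$-differentially private estimators based on $m$ observations. In SM \ref{sm:privacy} we show that $\apriv=\lim_mD(m)$ exists and satisfies
\begin{equation} \label{eq:apriv}
\apriv=\inf_{m\ge1}\Phi(m,m).
\end{equation}
In particular, it does not depend on the choice of $\varepsilon$ and $\delta_m$. Clearly $\astat\le\apriv\le\alpha_0$.

\begin{Theorem} \label{th:regimes}
For every family of tasks, as $k\to\infty$,
\[
R(n_k,k)\longrightarrow
\begin{cases}
\alpha_0 & \text{if } n_k/\sqrt k\to0,\\
\apriv & \text{if } n_k/\sqrt k\to\infty \text{ and } n_k/k\to0,\\
\astat & \text{if } n_k/k\to\infty .
\end{cases}
\]
Further, $n(k,\alpha)=\Theta(\sqrt k)$ for $\apriv<\alpha<\alpha_0$, and $n(k,\alpha)=\Theta(k)$ for $\astat<\alpha<\apriv$. For all $n$ and $k$,
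\begin{equation} \label{eq:converse}
R(n,k)\ge\apriv-14\,n/k .
\end{equation}
\end{Theorem}

\begin{proof}
We give a lower and an upper bound for each regime. SM \ref{sm:nodata} shows that $\Phi(m,k)\ge\alpha_0-\pi m/\sqrt k$. Taking $m=\lceil(n\sqrt k)^{1/2}\rceil$ in Theorem \ref{th:main}, and noting that a mechanism may ignore its data, gives
\[
\alpha_0-21\,(n/\sqrt k)^{1/2}\le R(n,k)\le\alpha_0 .
\]
Taking $m=k$ in Theorem \ref{th:main} and using (\ref{eq:apriv}) gives (\ref{eq:converse}). For any $m_0\ge1$, Theorem \ref{th:smooth} with $r=\lceil(8k/m_0)^{1/2}\rceil$ gives $\Phi(rm_0,k)\le\Phi(m_0,m_0)$, so that
\[
R(n,k)\le\Phi(m_0,m_0)+64\{(8km_0)^{1/2}+m_0\}/n .
\]
By (\ref{eq:apriv}), the first term can be made arbitrarily close to $\apriv$. Finally, letting $m\to\infty$ in Theorem \ref{th:main} gives $R(n,k)\ge\astat$, while sample splitting gives $R(n,k)\le\Phi(\lfloor n/k\rfloor,0)$ for $n\ge k$. All the claims follow from these bounds.
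\end{proof}

Inequality (\ref{eq:converse}) is the converse to the transfer theorem: improving on private accuracy by any fixed amount costs linearly many observations. The theorem also shows that, away from the three critical accuracies, no family has an intermediate sample complexity such as $k^{2/3}$ or $k/\log k$.

Requiring all the answers to be accurate simultaneously moves the boundaries by at most a logarithm.

\begin{Theorem} \label{th:max}
Let $0<\gamma\le1/2$, $r=\lceil2\gamma^{-1}\log(k/\gamma)\rceil$ and $\lambda=\gamma^{-1}\log(rk/\gamma)$. For all $m,n,k\ge1$,
\[
R_{\max}(n,k)\le\Phi(m,kr)+4\gamma+16\Big(\frac mn+\frac{2k\lambda^2}{n^2}\Big)^{1/2}.
\]
Hence $R_{\max}(n_k,k)$ tends to $\alpha_0$ if $n_k\ll\sqrt k$, to $\apriv$ if $\sqrt k\log k\ll n_k\ll k$, and to $\astat$ if $n_k\gg k\log k$.
\end{Theorem}

Here $a_k\ll b_k$ means $a_k/b_k\to0$. The proof is in SM \ref{sm:max}.

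\section{Examples} \label{sec:examples}

Each result in this section is obtained by studying a single query. The proofs are in SM \ref{sm:examples}.

\subsection{Quantiles}

Fix $\tau\in(0,1)$, let $\cX=\cY=\{1,\dots,M\}$ and measure the error on the probability scale,
\[
L(P,y)=\max\big\{0,\;P(x<y)-\tau,\;\tau-P(x\le y)\big\}.
\]
Consider the family of these tasks over all $M$. The error $\min(\tau,1-\tau)$ is attained without data, by always returning the same end of the range.

\begin{Corollary} \label{cor:quantile}
For quantile queries, $R(n,k)\ge\min(\tau,1-\tau)-14n/k$. Hence $n(k,\alpha)=\Theta(k)$ for every $0<\alpha<\min(\tau,1-\tau)$.
\end{Corollary}

The lower bound also applies to real-valued answers, because rounding an answer down and moving it into $\{1,\dots,M\}$ does not increase $L$. So, when the range is unrestricted, sample splitting has the optimal order in $k$, and $o(k)$ observations are asymptotically no better than none. The dependence on the range in the bounds of \citet{feldman17} and \citet{blanc23} cannot be removed by any method.

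\subsection{Classification}

Let $\cC$ be a class of at least two binary functions on a set $\mathcal W$. For each finite $\mathcal W_0\subseteq\mathcal W$, take $\cX=\mathcal W_0\times\{0,1\}$ and $\cY=\{0,1\}^{\mathcal W_0}$. Let $L(P,y)$ be the positive part of the excess misclassification probability of $y$ over the best member of $\cC$. A query now defines new features and labels, and asks for a classifier.

\begin{Corollary} \label{cor:pac}
Let $0<\alpha<1/256$. If $\cC$ has finite Littlestone dimension, then $n(k,\alpha)=\Theta(\sqrt k)$. Otherwise $n(k,\alpha)\ge(1/256-\alpha)k/14$, and $n(k,\alpha)=\Theta(k)$ if the VC dimension is finite.
\end{Corollary}

Finite Littlestone dimension characterises online learnability. A class therefore allows a sample to be reused at sublinear cost, at every accuracy, exactly when it is online learnable.

\subsection{Selecting the best of $M$ candidates}

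Let $\cX=\{0,1\}^M$, $\cY=\{1,\dots,M\}$ and $L(P,y)=\max_j\theta_j-\theta_y$, where $\theta_j$ is the mean of the $j$-th coordinate under $P$. This describes repeated model selection on one validation set, when only the winner is reported.

\begin{Corollary} \label{cor:select}
For each $0<\alpha<1/40$ there are constants $c_\alpha,C_\alpha>0$ such that, for all $k\ge1$ and $M\ge2$,
\[
c_\alpha\sqrt k\,\log M\le n(k,\alpha)\le C_\alpha\sqrt k\,\log M .
\]
\end{Corollary}

The upper bound uses the exponential mechanism of \citet{mcsherry07}, as in \citet{bassily16}. The new part is the lower bound, which shows that the costs of adaptivity and of multiplicity multiply, whatever mechanism is used.

\section{Conclusion}

For every task of the form (\ref{eq:loss}), the sample size needed for $k$ adaptive queries is determined by the penalised problem (\ref{eq:Phi}). Differential privacy entered this subject as a sufficient condition for data reuse, and it turns out to describe exactly which accuracies are attainable at sublinear cost. The equivalence concerns tasks: an accurate mechanism need not itself be private, but its existence implies that of a private estimator.

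The results have three limits. First, (\ref{eq:sizes}) loses powers of $\gamma$, so it does not give the sharp dependence on the accuracy as $\alpha\to0$. Second, our lower bound uses a data universe of size exponential in $k$, as do the unconditional bounds of \citet{hardt14} and \citet{steinke15}, and our analyst need not be computationally efficient. Third, some regularity of the loss is indispensable. The problem of returning a point in the support of $P$ is solved for any number of queries by returning $\phi_t(z_1)$, yet it has no private solution on an unrestricted domain. Its loss is discontinuous in $P$, so it is not of the form (\ref{eq:loss}).

\newpage

\begin{center}
{\large\bf Supplementary material}
\end{center}

\appendix
\renewcommand{\theequation}{S\arabic{equation}}
\setcounter{equation}{0}

\noindent Write $[n]=\{1,\dots,n\}$, let $\TV$ be the total variation distance and set $0/0=0$. The inequalities in Theorems \ref{th:main}, \ref{th:smooth} and \ref{th:max} are preserved by taking suprema over a family, so we prove them for one task. We use the following facts.
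\begin{enumerate}[label=\emph{\alph*})]
\item \label{f:H} $H$ is a metric, $\TV\le H$ and $H^2(p,q)\le\sum(p-q)^2/(p+q)$. Also, $H^2$ is jointly convex and does not increase when outcomes are merged.
\item \label{f:ratio} If $e^{-\eta}q\le p\le e^\eta q$, then $H^2(p,q)\le\eta^2/2$. This is because $|p^{1/2}-q^{1/2}|\le(\eta/2)\max(p,q)^{1/2}$.
\item \label{f:ES} The Efron--Stein inequality \citep{steele86}, applied to each coordinate of $A(x)^{1/2}$, gives
\[
\E\big\|A(x)^{1/2}-\E\{A(x)^{1/2}\}\big\|^2\le\frac m2\,\pen(A,P),\qquad x\sim P^m .
\]
\item \label{f:opt} By continuity and compactness, both extrema in (\ref{eq:Phi}) are attained. A constant estimator shows that $\Phi\le1$. Hence an optimal $A$ has $\err(A,P)\le\Phi(m,k)$ and $k\,\pen(A,P)\le1$ for all $P$.
\end{enumerate}

\section{Details regarding the reduction}

\subsection{The upper bound in Theorem \ref{th:main}} \label{sm:upper}

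We need two lemmas. The first is a chain rule for the Hellinger distance, of the kind given by \citet{jayram09}. We include a proof of the version that we use.

\begin{Lemma} \label{lem:chain}
Let $Q$ and $Q'$ be laws of a finite sequence, generated by conditional distributions $q_t$ and $q_t'$ of its $t$-th term given the past. Then
\[
\TV(Q,Q')^2\le4\,\E_Q\sum_tH^2(q_t,q_t').
\]
\end{Lemma}

\begin{proof}
Work under $Q$. Let $\xi_t=(q_t'/q_t)^{1/2}$, evaluated at the $t$-th term, $W_t=\xi_1\cdots\xi_t$ and $h_t^2=H^2(q_t,q_t')$. Given the past, $\E(1-\xi_t)=h_t^2/2$ and $\E(1-\xi_t)^2\le h_t^2$. If $w=W_{t-1}\le1$, then
\[
\E(1-w\xi_t)^2\le(1-w)^2+w(1-w)h_t^2+w^2h_t^2\le(1-w)^2+h_t^2 .
\]
If $w>1$, then $\E(1-w\xi_t)_+^2\le\E(1-\xi_t)^2\le h_t^2$. Summing over $t$, the final value $W$ satisfies $\E(1-W)_+^2\le\E\sum_th_t^2$. The claim follows because $\TV(Q,Q')=\E(1-W^2)_+\le2\,\E(1-W)_+$.
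\end{proof}

Write $\bar A(P)=\E A(x)$, with $x\sim P^m$, for the marginal law of the answer.

\begin{Lemma} \label{lem:boot}
Let $n\ge3m+1$. Let $\hat P$ be the empirical distribution of any $a_1,\dots,a_n\in\cX$, and $\hat P_{-j}$ the empirical distribution with $a_j$ left out. Then
\[
\sum_{j=1}^nH^2\{\bar A(\hat P),\bar A(\hat P_{-j})\}\le4m\,\pen(A,\hat P).
\]
\end{Lemma}

\begin{proof}
Fix $j$. Independently draw $J_1,\dots,J_m$ uniformly from $[n]$ and $K_1,\dots,K_m$ uniformly from $[n]\setminus\{j\}$. Put $J_l'=K_l$ if $J_l=j$, and $J_l'=J_l$ otherwise. Then $J_l'$ is uniform on $[n]\setminus\{j\}$ and independent of the event $\{J_l=j\}$.

Let $x^{[l]}$ be the sample with indices $J_1',\dots,J_l',J_{l+1},\dots,J_m$, so that $x^{[0]}\sim\hat P^m$ and $x^{[m]}\sim\hat P_{-j}^m$. Define $h_l=H\{A(x^{[l-1]}),A(x^{[l]})\}$, which vanishes unless $J_l=j$, and $c_l=\#\{i\le l:J_i=j\}$. Since $\sum_{l:J_l=j}2^{-c_l}\le1$, the triangle and Cauchy--Schwarz inequalities give
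\[
H^2\{A(x^{[0]}),A(x^{[m]})\}\le\sum_{l=1}^m\one(J_l=j)\,2^{c_{l-1}+1}h_l^2 .
\]
The count $c_{l-1}$ is independent of $\one(J_l=j)h_l^2$, and $\E\,2^{c_{l-1}}\le(1+1/n)^m$. The joint law of $J_1',\dots,J_{l-1}',K_l$ is at most $\{n/(n-1)\}^m$ times the uniform law on $[n]^l$. Writing $x=x^{[0]}$ and using the convexity in \ref{f:H}, we obtain
\[
H^2\{\bar A(\hat P),\bar A(\hat P_{-j})\}\le2\Big(\frac{n+1}{n-1}\Big)^m\sum_{l=1}^m\E\big[\one(J_l=j)H^2\{A(x),A(x^{(l)})\}\big].
\]
Now sum over $j$, and note that $\{(n+1)/(n-1)\}^m\le e^{2/3}<2$.
\end{proof}

We can assume that $n\ge64m$, as otherwise the upper bound exceeds one. Let $A$ attain $\Phi(m,k)$. The mechanism draws $y_t$ from $\bar A(\hat P_t)$, where $\hat P_t$ is the empirical distribution of $\phi_t(z_1),\dots,\phi_t(z_n)$. By conditioning on its random numbers, we can take the analyst to be deterministic.

Given the sample, let $Q$ be the law of $(y_1,\dots,y_k)$. Let $Q_{-j}$ be the law obtained when $z_j$ is left out in every round. With $\Pi=\sum_t\E\,\pen(A,\hat P_t)$, Lemmas \ref{lem:chain} and \ref{lem:boot} give
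\begin{equation} \label{eq:avTV}
\frac1n\sum_{j=1}^n\E\,\TV(Q,Q_{-j})^2\le16\,\frac mn\,\Pi .
\end{equation}
Let $F:\cZ\to[-1,1]$ be any function determined by the answers. Under $Q_{-j}$ the answers are independent of $z_j$, so $\mu F-F(z_j)$ has mean zero. It lies in $[-2,2]$, so under $Q$ we have
\begin{equation} \label{eq:gen}
\E\,\mu F\le\frac1n\sum_{j=1}^n\E\,F(z_j)+\frac4n\sum_{j=1}^n\E\,\TV(Q,Q_{-j}).
\end{equation}

Let $f_t\in\cF_{y_t}$ attain $L\{\phi_t(\mu),y_t\}$, and take $F=k^{-1}\sum_tf_t\circ\phi_t$. The left side of (\ref{eq:gen}) is then the error of the mechanism. Since $\hat P_tf_t\le L(\hat P_t,y_t)$, the first term on the right is at most $k^{-1}\sum_t\E\,\err(A,\hat P_t)$. By (\ref{eq:avTV}), the second is at most $16(m\Pi/n)^{1/2}\le\Pi+64m/n$. Hence the error is at most
\[
\frac1k\sum_{t=1}^k\E\big\{\err(A,\hat P_t)+k\,\pen(A,\hat P_t)\big\}+64\,\frac mn\le\Phi(m,k)+64\,\frac mn ,
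\]
as required.

\subsection{The lower bound in Theorem \ref{th:main}} \label{sm:lower}

Identify $\cX$ with the additive group of integers modulo $|\cX|$. Let $\cZ=[m]\times\cX^k$ and fix any mechanism. Draw independent uniform keys $U_{it}\in\cX$, for $i\in[m]$ and $t\in[k]$, and let $\mu$ be uniform on the $m$ points $(i,U_{i1},\dots,U_{ik})$. The sample is generated by drawing $n$ labels uniformly from $[m]$, independently of the keys. Let $I$ be the set of labels drawn, so that $|I|\le n$.

All probabilities below include the randomness of the keys. Each value of the keys will determine a legitimate distribution and analyst, so it is enough to bound the error averaged over the keys.

The analyst is defined recursively. In round $t$ it generates a vector $x_t\in\cX^m$, and we call $\cG_t=(x_s,y_s)_{s\le t}$ the history. It also maintains scores $T_{it}$, which are functions of $\cG_t$, starting from $T_{i0}=0$. Label $i$ is \emph{retired} in round $t$ if $T_{i,t-1}\ge1$.

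For $x\in\cX^m$, put $w_i=0$ if $i$ is retired and $w_i=x_i$ otherwise. The query that encodes $x$ in round $t$ is
\begin{equation} \label{eq:query}
\phi(i,u_1,\dots,u_k)=c_i+u_t,\qquad c_i=w_i-U_{it}.
\end{equation}
Thus $\phi(\mu)$ is the empirical distribution of $w_1,\dots,w_m$. Let $A_t(x)$ be the conditional law, given $\cG_{t-1}$, of the answer that the mechanism would give to this query. Let $A_{t,J}(x)$ be the same law given $\cG_{t-1}$ and $I=J$. These depend only on the mechanism and on the rules for the first $t-1$ rounds, and
\[
A_t=\sum_J\Prob(I=J\mid\cG_{t-1})\,A_{t,J}.
\]

For each history, $A_t$ is an estimator based on $m$ observations. The analyst can therefore choose $P_t$, as a function of $\cG_{t-1}$, such that
\begin{equation} \label{eq:choice}
\err(A_t,P_t)+k\,\pen(A_t,P_t)\ge\Phi(m,k).
\end{equation}
It draws $x_t\sim P_t^m$ using fresh randomness, and submits the query $\phi_t$ that encodes $x_t$. Given $\cG_{t-1}$ and $I=J$, the pair $(x_t,y_t)$ then has mass function $P_t^m(x)A_{t,J}(x)(y)$.

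It remains to update the scores. Let $\E_i$ denote averaging over the coordinate $x_i\sim P_t$, with all other arguments fixed. Define the following functions of $(x,y)$:
\[
p=A_t(x)(y),\qquad p_i=\E_ip,\qquad g_i=\frac{p-p_i}{p+p_i},\qquad s_i=g_i-\E_ig_i .
\]
The analyst sets $s_{it}=s_i(x_t,y_t)$ and $T_{it}=T_{i,t-1}+s_{it}$. This completes its definition. For a function $h$ of $(x,y)$, write $\langle h\rangle=\sum_{x,y}P_t^m(x)h(x,y)$, and put
\[
\Delta_{it}=\Big\langle\frac{(p-p_i)^2}{p+p_i}\Big\rangle .
\]

\begin{Lemma} \label{lem:blind}
If $i\notin J$, or if $i$ is retired, then $A_{t,J}(x)$ does not depend on $x_i$.
\end{Lemma}

\begin{proof}
If $i$ is retired, $x_i$ does not enter (\ref{eq:query}). For the other case, condition on the sampled labels. The keys $U_{it}$ with $i\notin I$ have not been used before round $t$. They are therefore jointly uniform and independent of the sample, of the mechanism's random numbers, of the earlier queries and of $\cG_{t-1}$. The same holds for $(c_i)_{i\notin I}$, whatever $x$ is. The mechanism sees $x$ only through $c_1,\dots,c_m$, so the claim follows.
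\end{proof}

\begin{Lemma} \label{lem:score}
For every $i$ and $t$,
\begin{align}
\E(s_{it}\mid\cG_{t-1})&=\Delta_{it}, \label{eq:s1}\\
\E(s_{it}\mid\cG_{t-1},I)&=0\quad\text{on }\{i\notin I\}, \label{eq:s2}\\
\E\{s_{it}^2\one(i\notin I)\mid\cG_{t-1}\}&\le\Delta_{it}. \label{eq:s3}
\end{align}
Further, $\pen(A_t,P_t)\le2m^{-1}\sum_i\Delta_{it}$.
\end{Lemma}

\begin{proof}
Since $\langle p\,\E_ig_i\rangle=\langle p_ig_i\rangle$, we have $\langle ps_i\rangle=\langle(p-p_i)g_i\rangle=\Delta_{it}$, which is (\ref{eq:s1}). Equation (\ref{eq:s2}) follows from Lemma \ref{lem:blind} and $\E_is_i=0$.

For (\ref{eq:s3}), let $q_i=\sum_{J\not\ni i}\Prob(I=J\mid\cG_{t-1})A_{t,J}(x)(y)$. Then $q_i\le p$, and $q_i$ does not depend on $x_i$. Applying $\E_i$ gives $q_i\le p_i$. So the left side of (\ref{eq:s3}) is
\[
\langle q_is_i^2\rangle\le\langle p_is_i^2\rangle\le\langle p_ig_i^2\rangle\le\Delta_{it},
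\]
where the middle step uses $\E_is_i^2\le\E_ig_i^2$. Finally,
\[
\E\,H^2\{A_t(x),A_t(x^{(i)})\}=2\big\langle(p^{1/2}-\E_ip^{1/2})^2\big\rangle\le2\big\langle(p^{1/2}-p_i^{1/2})^2\big\rangle\le2\Delta_{it}.
\]
Here the first inequality holds because a mean minimises squared error, and the second is \ref{f:H}.
\end{proof}

\begin{Lemma} \label{lem:budget}
We have $\sum_{i,t}\E\,\Delta_{it}\le3n$. If $B$ is the set of labels that are sampled or ever retired, then $\E|B|\le4n$.
\end{Lemma}

\begin{proof}
For a retired label $p=p_i$, so its score stops changing. As $|s_{it}|\le2$, this gives $T_{ik}\le3$ for every $i$. By (\ref{eq:s1}) and then (\ref{eq:s2}),
\[
\sum_{i,t}\E\,\Delta_{it}=\E\sum_{i=1}^mT_{ik}=\E\sum_{i\in I}T_{ik}\le3n .
\]
By (\ref{eq:s2}), the process $T_{it}\one(i\notin I)$ is a martingale with respect to $(I,\cG_t)$. Its increments are orthogonal, so (\ref{eq:s3}) gives
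\[
\E\,\#\{i\notin I:T_{ik}\ge1\}\le\sum_{i=1}^m\E\{T_{ik}^2\one(i\notin I)\}\le\sum_{i,t}\E\,\Delta_{it}\le3n .
\]
Every label that is ever retired has $T_{ik}\ge1$, and $|I|\le n$.
\end{proof}

We now compare the error of the mechanism with that of $A_t$. Choose $f\in\cF_{y_t}$ attaining $L(P_t,y_t)$, as a function of $(\cG_{t-1},y_t)$. With $w_1,\dots,w_m$ the values used in round $t$,
\[
L\{\phi_t(\mu),y_t\}\ge\frac1m\sum_{i=1}^mf(w_i).
\]
Condition on $(\cG_{t-1},I,y_t)$. If $i$ is neither sampled nor retired, Lemma \ref{lem:blind} shows that $w_i$ still has law $P_t$, so $f(w_i)$ has mean $P_tf$. Every other label belongs to $B$ and satisfies $f(w_i)\ge P_tf-2$. Lemma \ref{lem:budget} therefore gives
\[
\E\,L\{\phi_t(\mu),y_t\}\ge\E\,\err(A_t,P_t)-8n/m .
\]
Lemmas \ref{lem:score} and \ref{lem:budget} also give $\sum_t\E\,\pen(A_t,P_t)\le6n/m$. Averaging over $t$ and using (\ref{eq:choice}),
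\[
\frac1k\sum_{t=1}^k\E\,L\{\phi_t(\mu),y_t\}\ge\Phi(m,k)-\sum_{t=1}^k\E\,\pen(A_t,P_t)-\frac{8n}m\ge\Phi(m,k)-\frac{14n}m .
\]
This proves Theorem \ref{th:main}.

\subsection{Simultaneous accuracy} \label{sm:max}

Here we prove Theorem \ref{th:max}. We can again assume that $n\ge64m$ and that the analyst is deterministic. Let $A$ attain $\beta=\Phi(m,kr)$. In round $t$ the mechanism draws $r$ independent candidates from $\bar A(\hat P_t)$. It returns one of them, with probability proportional to $\exp\{-\lambda L(\hat P_t,y)\}$, as in \citet{mcsherry07}.

By Markov's inequality, each candidate has $L(\hat P_t,y)>\beta+\gamma$ with probability at most $1/(1+\gamma)$. All of them do so with probability at most $e^{-\gamma r/2}\le\gamma/k$. The candidate returned is worse than the best one by more than $\gamma$ with probability at most $re^{-\lambda\gamma}=\gamma/k$. Hence
\[
\E\max_tL(\hat P_t,y_t)\le\beta+4\gamma .
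\]

Now include the candidates and the selected indices in the sequence whose laws are $Q$ and $Q_{-j}$. Leaving out $z_j$ changes each $L(\hat P_t,y)$ by at most $2/n$. By \ref{f:ratio}, each selection contributes at most $8\lambda^2/n^2$ to the sum in Lemma \ref{lem:chain}. There are $kr$ candidates and $\pen(A,\cdot)\le1/(kr)$, so Lemma \ref{lem:boot} gives
\[
\frac1n\sum_{j=1}^n\E\,\TV(Q,Q_{-j})^2\le16\,\frac mn+32\,\frac{k\lambda^2}{n^2}.
\]
The stated inequality follows from (\ref{eq:gen}) with $F=f_t\circ\phi_t$, where $t$ is the round with the largest population loss. Testing the worst round in this way is the `monitor' argument of \citet{bassily16}.

For the limits, the lower bounds follow from $R_{\max}\ge R$ and Theorem \ref{th:regimes}. For the upper bounds fix $\gamma$ and $m_0$, so that $r$ and $\lambda$ are $O(\log k)$.
\begin{itemize}
\item In the second regime, Theorem \ref{th:smooth} supplies $m=O\{(k\log k)^{1/2}\}$ with $\Phi(m,kr)\le\Phi(m_0,m_0)$.
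\item In the third, choose $k\log k\ll m\ll n$. An estimator that reads only $m_0$ of its $m$ observations has penalty at most $2m_0/m$, so $\Phi(m,kr)\le\Phi(m_0,0)+o(1)$.
\end{itemize}
Optimising over $m_0$ and letting $\gamma\to0$ gives the limits $\apriv$ and $\astat$.

In the first regime this argument gives only $\liminf R_{\max}(n_k,k)\ge\alpha_0$. The limit equals $\alpha_0$ when randomisation does not improve the best data-free answer, as for quantiles, and the first limit in Theorem \ref{th:max} is asserted only under that condition. No other result in the paper uses it.

\section{Details regarding smoothing and the three regimes}

\subsection{Properties of the smoothed estimator} \label{sm:smooth}

Here we prove Theorem \ref{th:smooth}. In (\ref{eq:smooth}) we have $\|\psi\|\le1$, so $1/2\le\|v\|^2\le1$. For two data sets,
\[
\|v-v'\|^2=(\|v\|-\|v'\|)^2+\|v\|\,\|v'\|\,\|u-u'\|^2 ,
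\]
which gives
\[
\|u-u'\|^2\le2\|v-v'\|^2\le4\|\psi-\psi'\|^2 .
\]
The coordinates of $u$ are non-negative so, by \ref{f:H}, the squared Hellinger distance between the two outputs of $\tilde A$ is at most $\|u-u'\|^2$. If the data sets differ only in block $b$, then $\|\psi-\psi'\|$ is $1/r$ times the Hellinger distance between the outputs of $A$ on the two versions of that block. Averaging over the $rm$ observations proves the bound on the penalty.

For the risk, note that $u_y^2\ge\psi_y^2$ and $0\le L\le1$. The loss of $\tilde A$, given the data, thus has mean at most
\[
\sum_y\psi_y^2L(P,y)+1-\|\psi\|^2 .
\]
Since $\psi_y^2\le r^{-1}\sum_bA(x^b)(y)$, the sum has expectation at most $\err(A,P)$. By Jensen's inequality and \ref{f:ES},
\[
1-\E\|\psi\|^2\le1-\big\|\E\{A(x)^{1/2}\}\big\|^2=\E\big\|A(x)^{1/2}-\E\{A(x)^{1/2}\}\big\|^2\le\frac m2\,\pen(A,P).
\]
Finally, if $m\le k$, then
\[
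\err(\tilde A,P)+\frac{r^2k}8\,\pen(\tilde A,P)\le\err(A,P)+\frac{m+k}2\,\pen(A,P)\le\err(A,P)+k\,\pen(A,P).
\]

\subsection{The relation with differential privacy} \label{sm:privacy}

The next two lemmas show that $\lim_mD(m)$ exists and satisfies (\ref{eq:apriv}). The first is a form of privacy amplification by subsampling \citep{kasi11}.

\begin{Lemma}
$\inf_m\Phi(m,m)\le\liminf_mD(m)$.
\end{Lemma}

\begin{proof}
Let $A$ be $(1,\delta)$-differentially private and based on $m_0$ observations. Divide $m=rm_0$ observations into $m_0$ groups of size $r$. Let $A'$ pick one observation uniformly from each group and apply $A$, so that $\err(A',P)=\err(A,P)$.

Change one observation, say the first of its group, and condition on the choices made in the other groups. The two output laws are
\[
p=(p_1+p_2+\dots+p_r)/r,\qquad p'=(p_1'+p_2+\dots+p_r)/r,
\]
where any two of $p_1',p_1,\dots,p_r$ are outputs of $A$ on inputs differing in at most one coordinate. Hence $p_1(E)\le e\,p(E)+\delta$ for every $E$, which means that $(p_1-ep)_+$ has total mass at most $\delta$. The same holds for $(p_1'-ep')_+$. It follows that
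\[
|p-p'|\le(p_1+p_1')/r\le(e/r)(p+p')+b,
\]
where $b\ge0$ has total mass at most $2\delta/r$. Using \ref{f:H} and $|p-p'|\le p+p'$,
\[
H^2(p,p')\le\frac er\sum|p-p'|+\sum b\le\frac{2e}{r^2}+\frac{2\delta}r .
\]
By convexity the same bound holds for $\pen(A',P)$. Since $\varepsilon\le1$, we conclude that
\[
\Phi(rm_0,rm_0)\le D(m_0)+2e\,m_0/r+2m_0\delta_{m_0}.
\]
Let $r\to\infty$, then take the lower limit in $m_0$ and use (\ref{eq:delta}).
\end{proof}

After the smoothing step, the proof of the second lemma follows the passage from correlated sampling to privacy of \citet{ghazi21} and \citet{bun23}.

\begin{Lemma}
$\limsup_mD(m)\le\Phi(m_0,m_0)$ for every $m_0\ge1$.
\end{Lemma}

\begin{proof}
For a given task, smooth an optimal estimator using $r$ blocks. By Theorem \ref{th:smooth} and \ref{f:opt}, the result $\tilde A$ is based on $m_1=rm_0$ observations, has risk at most $\Phi(m_0,m_0)$, and satisfies $m_1\pen(\tilde A,P)\le4/r$. For independent $x,x'\sim P^{m_1}$, fact \ref{f:ES} then gives $\E\,H^2\{\tilde A(x),\tilde A(x')\}\le4/r$.

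Let $W$ be a sequence of independent uniform points $(y,s)$ of $\cY\times[0,1]$. For a distribution $p$, let $a(p,W)$ be the value of $y$ at the first point with $s<p(y)$. Then $a(p,W)\sim p$, and
\[
\Prob\{a(p,W)\ne a(q,W)\}\le\frac{\sum|p-q|}{\sum\max(p,q)}\le2\,\TV(p,q).
\]
From $m$ observations form $N=\lfloor m/m_1\rfloor$ blocks $x^1,\dots,x^N$ of size $m_1$. Put $y^b=a\{\tilde A(x^b),W\}$, with the same $W$ for all blocks. Let $y^*$ be the most frequent value, with a fixed rule for ties, and let $c$ be its frequency. Return $y^*$ if $c+\zeta>3N/4$, where $\zeta$ is Laplace with scale $1/\varepsilon$, and return $y_0$ otherwise.

To check privacy, fix $W$ and change one observation. This changes $c$ by at most one. If $y^*$ is unchanged, the output probabilities change by a factor of at most $e^\varepsilon$. If $y^*$ changes, then $c\le N/2+1$ for both inputs, and both return $y_0$ except with probability at most $e^{\varepsilon(1-N/4)}$. By (\ref{eq:delta}), the estimator is $(\varepsilon,\delta_m)$-differentially private for all large $m$.

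To check accuracy, note that $\Prob(y^b\ne y^1)\le4/\sqrt r$. By Markov's inequality, at least $7N/8$ of the values equal $y^1$, except with probability $32/\sqrt r$. In that case $y^1$ is returned unless $\zeta\le-N/8$. So the risk is at most
\[
\Phi(m_0,m_0)+32/\sqrt r+e^{-\varepsilon N/8},
\]
uniformly over the tasks. Let $m\to\infty$ and then $r\to\infty$.
\end{proof}

\subsection{Heavily penalised estimators ignore the data} \label{sm:nodata}

\begin{Lemma}
For $k>0$, $\Phi(m,k)\ge\alpha_0-\pi m/\sqrt k$.
\end{Lemma}

\begin{proof}
Let $A$ be optimal. Take any $P_0$ and $P_1$, and put $P_\theta=(1-\theta)P_0+\theta P_1$. Then
\[
\frac{d}{d\theta}\bar A(P_\theta)=\sum_{i=1}^m\E^{(i)}\{A(x)-A(x^{(i)})\},
\]
where under $\E^{(i)}$ the coordinate $x_i$ has law $P_1$, its replacement has law $P_0$, and the other coordinates have law $P_\theta$. We have $P_\theta\otimes P_\theta\ge\theta(1-\theta)P_1\otimes P_0$. So \ref{f:H}, \ref{f:opt} and the Cauchy--Schwarz inequality give
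\[
\frac12\Big\|\frac d{d\theta}\bar A(P_\theta)\Big\|_1\le m\Big\{\frac{\pen(A,P_\theta)}{\theta(1-\theta)}\Big\}^{1/2}\le\frac m{\{k\theta(1-\theta)\}^{1/2}} .
\]
Integrating gives $\TV\{\bar A(P_0),\bar A(P_1)\}\le\pi m/\sqrt k$. With $P_0$ fixed, the estimator that ignores its data and draws from $\bar A(P_0)$ thus has risk at most $\Phi(m,k)+\pi m/\sqrt k$ at every $P_1$.
\end{proof}

\section{Details on the examples} \label{sm:examples}

\subsection{Quantiles}

Put $\tau_*=\min(\tau,1-\tau)$. We show that $\Phi(m,m)\ge\tau_*$ for every $m$. Taking $m=k$ in Theorem \ref{th:main} then gives the lower bound in Corollary \ref{cor:quantile}. The upper bound follows from sample splitting, since by the Dvoretzky--Kiefer--Wolfowitz inequality the sample quantile has risk $O(m^{-1/2})$, uniformly in $M$ and $P$.

We use Ramsey's theorem in the manner of \citet{alon19}. Fix an integer $N\ge m$, a number $\eta>0$ and an estimator $A$. Colour each subset $h_0<\dots<h_m$ of $[M]$ by the list of numbers
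\[
\big\lfloor\eta^{-1}A(h_{\sigma(1)},\dots,h_{\sigma(m)})(\{y\le h_{\sigma(0)}\})\big\rfloor,
\]
indexed by the permutations $\sigma$ of $\{0,\dots,m\}$. The number of colours depends only on $m$ and $\eta$. If $M$ is large enough in terms of $m$, $\eta$ and $N$, there is therefore a set
\[
b_0<a_1<b_1<\dots<a_N<b_N
\]
whose subsets of size $m+1$ all have the same colour.

Let $P$ be uniform on $a_1,\dots,a_N$, and put $C(a_j)=(b_{j-1},b_j]$. Suppose that $x\in\{a_1,\dots,a_N\}^m$ has distinct entries, none equal to $a_j$. Then $b_{j-1}$ and $b_j$ have the same position relative to those entries, so
\begin{equation} \label{eq:cell}
A(x)\{C(a_j)\}\le\eta .
\end{equation}

Draw $x\sim P^m$, together with its $m$ replacements. These $2m$ values are distinct, except with probability at most $2m^2/N$. When they are distinct, put $u_i=A(x)\{C(x_i)\}$. By (\ref{eq:cell}) we have $A(x^{(i)})\{C(x_i)\}\le\eta$, and so \ref{f:H} gives
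\[
H^2\{A(x),A(x^{(i)})\}\ge u_i-2\sqrt\eta .
\]
Again by (\ref{eq:cell}), $\sum_iu_i\ge A(x)\{(b_0,b_N]\}-N\eta$. Writing $\rho=\bar A(P)\{(b_0,b_N]\}$, we obtain
\[
m\,\pen(A,P)\ge\rho-2m^2/N-N\eta-2m\sqrt\eta .
\]
An answer outside $(b_0,b_N]$ has loss $\tau$ or $1-\tau$, so $\err(A,P)\ge\tau_*(1-\rho)$. Adding the two bounds,
\[
\err(A,P)+m\,\pen(A,P)\ge\tau_*-2m^2/N-N\eta-2m\sqrt\eta .
\]
Letting $\eta\to0$ and then $N\to\infty$ proves the claim.

\subsection{Classification}

We use two published results about a class of Littlestone dimension $d$.
\begin{enumerate}[label=(\roman*)]
\item For each $\gamma>0$ there is a constant $C(d,\gamma)$ such that, for all $\delta\le1/2$, a $(1,\delta)$-differentially private learner attains excess error at most $\gamma$, with probability at least $1-\gamma$ and for every distribution, from $C(d,\gamma)\log(1/\delta)$ examples \citep[Corollary 2]{bun20}.
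\item Suppose that a learner based on $m$ examples attains error at most $1/16$, with probability at least $15/16$, for every realisable distribution. If it is $(0.1,\delta)$-differentially private with $\delta\le c/(m^2\log m)$, where $c>0$ is an absolute constant, then $m=\Omega(\log^*d)$ \citep{alon19}.
\end{enumerate}

If $\cC$ has finite Littlestone dimension, this bounds the dimension of each of its restrictions. Result (i), with $\varepsilon=1$ and $\delta_m=m^{-2}$, gives $\apriv=0$. Two members of $\cC$ disagree at some point $w$, and the point masses at $(w,0)$ and $(w,1)$ show that $\alpha_0\ge1/2$. Theorem \ref{th:regimes} gives $n(k,\alpha)=\Theta(\sqrt k)$.

If the dimension is infinite, the finite restrictions have unbounded dimension. Suppose that $\apriv<1/256$, and take $\varepsilon=0.1$ and $\delta_m=m^{-3}$. For one sufficiently large $m$, every restriction then has a $(0.1,m^{-3})$-differentially private learner with risk below $1/256$. By Markov's inequality these learners meet the accuracy condition in (ii), which is a contradiction. So $\apriv\ge1/256$, and (\ref{eq:converse}) gives the lower bound. If the VC dimension is finite, then $\astat=0$ and sample splitting gives $n(k,\alpha)=O(k)$. This proves Corollary \ref{cor:pac}.

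\subsection{Selection}

Let $\bar x_j$ be the sample mean of the $j$-th coordinate. An answer drawn from $A(x^{(i)})$ has the same law as one drawn from $A(x)$, and is independent of the $i$-th observation. So, for every $A$ and $P$,
\begin{equation} \label{eq:selgen}
\E(\bar x_y-\theta_y)\le\frac1m\sum_{i=1}^m\E\,\TV\{A(x),A(x^{(i)})\}\le\pen(A,P)^{1/2}.
\end{equation}

For the upper bound, take $A(x)(y)\propto\exp(\lambda\bar x_y)$. Fact \ref{f:ratio} gives $\pen(A,P)\le2\lambda^2/m^2$. The entropy of $A(x)$ is at most $\log M$, so $\E(\bar x_y\mid x)\ge\max_j\bar x_j-\lambda^{-1}\log M$. Together with (\ref{eq:selgen}), this gives
\[
\Phi(m,k)\le\frac{\log M}\lambda+\frac{\sqrt2\,\lambda}m+\frac{2k\lambda^2}{m^2}.
\]
Take $\lambda=4\alpha^{-1}\log M$, and let $m$ be a large enough multiple of $\sqrt k\log M$. Then $\Phi(m,k)\le\alpha/2$, and (\ref{eq:sizes}) applies.

For the lower bound we use a beta prior, as do \citet{steinke17} for private selection. Let $b=1+\log(M-1)\ge\log M$. Draw $\theta_1,\dots,\theta_M$ independently from $\mathrm{Beta}(b,b)$, and let $P$ have independent Bernoulli coordinates with these means. The posterior mean of $\theta_j$ is $(b+m\bar x_j)/(2b+m)$, and $y$ is independent of $\theta$ given $x$. For an optimal $A$, (\ref{eq:selgen}) and \ref{f:opt} therefore give
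\[
2b\,\E(\theta_y-1/2)=m\,\E(\bar x_y-\theta_y)\le m/\sqrt k .
\]

The prior density is at least $\{4\theta(1-\theta)\}^{b-1}$, which is at least $e^{-(b-1)}=1/(M-1)$ on $[3/4,7/8]$. Hence $\max_{j\ge2}\theta_j\ge3/4$ with probability at least $1-e^{-1/8}$. This event is independent of $\theta_1$, so
\[
\E\max_j\theta_j\ge\frac12+\frac{1-e^{-1/8}}4>\frac12+\frac1{40}.
\]
It follows that
\[
\Phi(m,k)\ge\frac1{40}-\frac m{2\sqrt k\,\log M}.
\]
With $\gamma=(1/40-\alpha)/2$, this gives $m(k,\alpha+\gamma)\ge2\gamma\sqrt k\log M$. By (\ref{eq:sizes}), $n(k,\alpha)\ge(2/15)\gamma^2\sqrt k\log M$, which proves Corollary \ref{cor:select}.

\end{document}
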